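\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\introname}{}
\newtheorem*{introinner}{\introname}
\newenvironment{restated}[1]{\renewcommand{\introname}{#1}\begin{introinner}}{\end{introinner}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vdm}{\mathsf{v}}
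\newcommand{\hdl}{\mathsf{H}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\title{A Vafa-Intriligator formula for singular quiver moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct quasimap invariants, from a fixed curve of any genus, for the moduli space $X$ of semistable representations of an acyclic quiver with arbitrary dimension vector and generic stability. Strictly semistable points are allowed, so $X$ is usually singular. The invariants are limits of invariants of a framed resolution, weighted by a $B$-field, and they do not depend on the framing. We prove that they form a topological field theory whose state space is the intersection cohomology of $X$, and we compute them by a Vafa-Intriligator formula, with no positivity assumption. It follows that Donaldson-Thomas invariants of acyclic quivers count solutions of Bethe equations, and that the refined invariant of a dimension vector divisible by $m$ is divisible by $1+y+\dots+y^{m-1}$.
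\end{abstract}

\subsection*{Notation}
We work over $\C$ and cohomology has complex coefficients. Fix a quiver without oriented cycles, with vertex set $I$ and $r_{ij}$ arrows from $i$ to $j$. For $e,e'\in\Z^I$ put
\[
r(e,e'):=\sum_{i,j} r_{ij}e_ie'_j,\qquad \chi(e,e'):=\sum_i e_ie'_i-r(e,e').
\]
Fix a dimension vector $d$ with positive entries. The group $G=\prod_i \mathrm{GL}_{d_i}$ acts on the linear space $V$ of representations of dimension $d$. A \textit{stability parameter} is a linear form $\theta:\Z^I\to\Z$ with $\theta(d)=0$. A representation $M$ with $\theta(M)=0$ is semistable if $\theta(M')\geq 0$ for all subrepresentations $M'$, and $X:=V\git G$ is the projective moduli space of \cite{King}.

We make two assumptions throughout. First, stable representations of dimension $d$ exist; we set $n:=\dim X$. Second, $\theta$ is \textit{generic}, meaning that $\chi$ is symmetric on the set
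\[
\cE:=\{e\in\Z_{\geq0}^I \;\vert\; e\leq d,\ e\neq 0,d,\ \theta(e)=0\}.
\]
For any $d$, this holds for all $\theta$ outside finitely many hyperplanes.
\begin{itemize}
\item $T\subseteq G$ is the diagonal torus and $x_a$, for $a\in A$, are its basic characters. Each index $a$ lies over a vertex, and for a vector $q$ indexed by $I$ we write $q_a$ for its entry at that vertex. A subset $S\subseteq A$ has a complement $S^c$, a cocharacter $1_S$ and a dimension vector $e$. We write $\theta(S):=\theta(e)$ and $q^S:=q^e=\prod_i q_i^{e_i}$.
\item $\fA$ is the list of weights of $V$: it contains $x_b-x_a$ once for each arrow from the vertex of $a$ to the vertex of $b$. We write $\Delta$ for the roots of $G$, $W$ for the Weyl group and $\vdm$ for the product of the positive roots.
\item $\ft:=\C^A/\C\cdot 1_A$, so $\C[\ft]\subseteq\C[x]$ is generated by the differences $x_b-x_a$. The ring of insertions is $\C[\ft]^W=H^\ast_{G/\C^\ast}(\mathrm{pt})$. We fix $a_0\in A$ and set $d\mu:=\bigwedge_{a\neq a_0}d(x_a-x_{a_0})$.
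\item $F_S$ is the product of the $\rho\in\fA$ with $\langle 1_S,\rho\rangle=1$, and $p_a:=\prod_{\rho\in\fA}\rho^{\langle 1_a,\rho\rangle}$. Thus $\prod_{a\in S}p_a=F_S/F_{S^c}$. The anticanonical character $\kappa:=\sum_{\rho\in\fA}\rho$ satisfies $\kappa(S)=\deg F_S-\deg F_{S^c}=\chi(e,d)-\chi(d,e)$, so it vanishes on $\cE$.
\end{itemize}

\section{Introduction}
A Vafa-Intriligator formula expresses the virtual number of maps from a fixed curve to a GIT quotient as a finite sum over the solutions of a system of Bethe equations. Such formulae are known for Grassmannians \cite{Bertram,SiebertTian,MarianOprea} and partial flag varieties \cite{OSX} in all genera. In genus zero they were proven by Szenes and Vergne \cite{SzenesVergne} for semi-positive toric varieties and by Ontani \cite{Ontani} for semi-positive quotients of linear spaces.

These results, like the quasimap theory of \cite{CKM} on which they can be based, require every semistable point to be stable. For quiver moduli this cannot be arranged when $d$ is not primitive. Quasimaps then have positive dimensional automorphism groups, and it is not clear what should replace the cohomology of the target as the state space. Halpern-Leistner and Fernandez Herrero \cite{HLH} define and compute $K$-theoretic indices of gauged maps without this hypothesis. In physics, Hori and Tong \cite{HoriTong,Hori} observed that a gauge theory with a singular quotient can still have finitely many vacua if its theta angle is suitably chosen. In other words, the Bethe side of the formula survives. We determine what it computes for quiver moduli:
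\begin{enumerate}
\item We define quasimap invariants of $X$ in every genus.
\item We show that they define a quantum product on the intersection cohomology $IH^\ast(X)$.
\item We prove a Vafa-Intriligator formula for them and apply it to Donaldson-Thomas invariants.
\end{enumerate}
As in \cite{Ontani}, the domain curve is fixed. We do not treat varying curves, nor quotients that do not come from quivers.

\subsubsection*{Invariants of a singular quotient}
The theta angle enters through the following notion.
\begin{definition}\label{defBfield}
A \textit{regular $B$-field} is a vector $c\in U(1)^I$ such that $c^d=1$ and $c^e\neq(-1)^{\chi(e,d-e)}$ for all $e\in\cE$.
\end{definition}
Regular $B$-fields always exist (Lemma \ref{existenceB}). We fix one and set $q_i:=c_it^{\theta_i}$, where $t$ is a formal variable.

Given $\nu\in\Z_{>0}^I$, let $Y\to X$ be the moduli space of representations with $\nu_i$ framing vectors at the vertex $i$ \cite{EngelReineke}. It is a smooth projective quotient of a linear space by $G$, and over the stable locus of $X$ it is a $\PP^{N-1}$-bundle, where $N:=\nu(d)=\sum_i\nu_id_i$. Let $Q_g(Y,\delta)$ be the space of quasimaps of degree $\delta\in\Z^I$ from a fixed curve of genus $g$. For $P\in\C[x]^W$, let $\mathrm{CW}(P)$ be the characteristic class of the universal bundle at a point of the curve, as in \cite[Section 2.1]{Ontani}, and set
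\[
\langle P\rangle^Y_g:=\sum_{\delta}s^{\nu(\delta)}q^\delta\int_{[Q_g(Y,\delta)]^{\mathrm{vir}}}\mathrm{CW}(P).
\]
The class $h:=\frac1N\sum_a\nu_ax_a$ restricts to the hyperplane class of the fibre $\PP^{N-1}$. We put $\langle Pe^h\rangle^Y_g:=\sum_j\langle Ph^j\rangle^Y_g/j!$. For the fibre itself this series is
\begin{align}\label{fibreSeries}
\langle e^h\rangle_g^{\PP^{N-1}}=\sum_{\zeta^N=1}e^{\zeta s}\big(N(\zeta s)^{N-1}\big)^{g-1}.
\end{align}
The invariants of $X$ are obtained by dividing out the fibre.
\begin{restated}{Theorem \ref{thmExistence}}
Let $P\in\C[\ft]^W$ and $g\geq0$. The coefficient of each power of $t$ in $\langle Pe^h\rangle^Y_g$ converges for all $s\in\C^\ast$. The coefficientwise limit
\[
\langle P\rangle_g:=\lim_{s\to+\infty}\frac{\langle Pe^h\rangle^Y_g}{\langle e^h\rangle^{\PP^{N-1}}_g}\in\C[[t]]
\]
exists and does not depend on $\nu$.
\end{restated}
When $\cE$ is empty this is the usual series of quasimap invariants of $X$ (Remark \ref{smoothCase}).

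\subsubsection*{Quantum intersection cohomology}
Define $QIH^\ast(X)$ as the quotient of the ring $\C[\ft]^W[[t]]$ by the kernel of the pairing $(P,P')\mapsto\langle PP'\rangle_0$. Recall that the \textit{handle element} of a Frobenius algebra is $\sum_i b_ib^i$, where $b_i$ and $b^i$ are dual bases.
\begin{restated}{Theorem \ref{thmQIH}}
The ring $QIH^\ast(X)$ is free of finite rank over $\C[[t]]$ and its pairing is perfect. There is a canonical isomorphism of graded vector spaces
\[
QIH^\ast(X)/(t)\simeq IH^\ast(X)
\]
which identifies this pairing with the intersection pairing. If $\hdl$ is the handle element, then $\langle P\rangle_g=\langle P\hdl^g\rangle_0$ for all $g$.
\end{restated}
Products on intersection cohomology have been constructed in other special situations \cite{LermanTolman,BradenProudfoot,SzenesTrapeznikova}. For symplectic singularities, McBreen and Proudfoot \cite{McBreenProudfoot} proposed to extract such a product from the quantum cohomology of a resolution.

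\subsubsection*{The Vafa-Intriligator formula}
Set $\sigma(q)_i:=(-1)^{d_i-1}q_i$. A \textit{Bethe root} is a point $x$ of $\ft$ with values in Puiseux series in $t$, which tends to $0$ with $t$, on which no weight vanishes, and which satisfies
\begin{align}\label{bethe}
p_a(x)=\sigma(q)_a\qquad\text{for all }a\in A.
\end{align}
It is \textit{simple} if the Jacobian $D_\fA:=\det\big(\sum_{\rho\in\fA}\langle1_a,\rho\rangle\langle1_b,\rho\rangle/\rho\big)_{a,b\neq a_0}$ is nonzero at $x$.
\begin{restated}{Theorem \ref{thmVI} (Vafa-Intriligator formula)}
There are finitely many Bethe roots, and
\[
\langle P\rangle_0=\frac1{|W|}\sum_{x}\Res_x\frac{P\prod_{\alpha\in\Delta}\alpha\,\prod_{\rho\in\fA}\rho^{-1}\,d\mu}{\prod_{a\neq a_0}\big(p_a/\sigma(q)_a-1\big)}.
\]
If they are all simple, then for every $g\geq 0$
\[
\langle P\rangle_g=\sum_{[x]}P(x)\left(\frac{D_\fA(x)\prod_{\rho\in\fA}\rho(x)}{\prod_{\alpha\in\Delta}\alpha(x)}\right)^{g-1},
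\]
where the sum is over the free $W$-orbits of Bethe roots.
\end{restated}
By a theorem of Meinhardt and Reineke \cite{MeinhardtReineke}, the polynomial
\[
\Omega_d(y):=\sum_k\dim IH^{2k}(X)\,y^k
\]
is the refined Donaldson-Thomas invariant of the quiver, up to a sign and a monomial. The genus one invariant $\langle1\rangle_1$ equals $\Omega_d(1)$, which is therefore a count of Bethe roots (Corollary \ref{corCount}). A symmetry of the roots then gives a statement in which quasimaps no longer appear.
\begin{restated}{Corollary \ref{corDivisibility}}
If $d$ is divisible by $m$, then $\Omega_d(y)$ is divisible by $1+y+\dots+y^{m-1}$.
\end{restated}

\subsection{Outline of the proofs}
\subsubsection{Proof of the existence of the invariants}
Ontani's abelianisation formula applies to the smooth target $Y$. Together with a toric computation, given in the appendix, it writes $\langle P\rangle^Y_0$ as a sum over the solutions of the Bethe equations of $Y$. At $t=0$ all the coordinates $x_a$ of such a solution have absolute value $|s|$. Hence $e^h$ is largest at the single point where they are all equal to $s$, and only the solutions that specialise to this point survive in the limit. Regularity of $c$ ensures that they form a finite family near $s=\infty$, where they become the Bethe roots of $X$.

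Using framings to avoid strictly semistable objects is a familiar idea \cite{JoyceSong,MeinhardtReineke}. Isolating the leading eigenvalue by exponential growth follows \cite{GGI}, and when $Y\to X$ is a projective bundle the splitting of its quantum cohomology is the subject of \cite{IritaniKoto}.

\subsubsection{Proof of the comparison with intersection cohomology}
At $t=0$, the antisymmetrised Bethe equations say that certain twisted commutators vanish in the cohomological Hall algebra. From the PBW theorem of Davison and Meinhardt we deduce that these commutators span a complement to the part coming from $IH^\ast(X)$. This bounds the rank of $QIH^\ast(X)$ from above. For the opposite bound it is enough to show that the class of a point has invariant $1$ modulo $t$, and this is a computation over the stable locus.

\subsubsection{Proof of the Vafa-Intriligator formula}
The two previous steps identify $QIH^\ast(X)$ with the anti-invariant functions on the scheme of Bethe roots, and the invariants with a Grothendieck residue on it. The formula is read off from this description.

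\section{Intersection cohomology and the Hall algebra}
\begin{lem}\label{existenceB}
Regular $B$-fields exist. Moreover, a vector $c\in U(1)^I$ with $c^d=1$ is regular if and only if $\sigma(c)^e\neq(-1)^{r(e,d-e)}$ for all $e\in\cE$.
\end{lem}
\begin{proof}
Let $L$ be the lattice spanned by $\cE$ and $d$. As $\chi$ is symmetric on $L$, the function $\psi(e):=(-1)^{\chi(e,d-e)}$ is a character of $L/\Z d$. This group has cyclic torsion, so it has an injective character $\psi'$ with values in $U(1)$. Any extension of $\psi\psi'$ to $\Z^I$ is regular. The second claim follows from
\begin{align}\label{signSigma}
\sigma(c)^e=(-1)^{\sum_ie_i(d_i-e_i)}c^e,
\end{align}
which holds because $e_i(e_i-1)$ is even.
\end{proof}

\subsection{The PBW theorem}
For $e\in\cE\cup\{0,d\}$, let $\cH_e$ be the cohomology of the stack of semistable representations of dimension $e$ and let $X_e$ be its moduli space. We write $|f|=e$ for $f\in\cH_e$. The Hall product of Kontsevich and Soibelman \cite[Theorem 2]{KS} is an associative product on symmetric polynomials. When $|f|+|g|=d$ it is
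\begin{align}\label{shuffle}
f\ast g=\sum_{S}f(x_{S^c})\,g(x_S)\,\frac{F_S}{E_S}.
\end{align}
Here $S\subseteq A$ runs over the subsets of dimension $|g|$, and $E_S$ is the product of the roots $\alpha$ with $\langle1_S,\alpha\rangle=1$. This product descends to the spaces $\cH_e$. We use two known results.

\begin{theorem}[Franzen-Reineke {\cite[Theorems 5.1 and 8.1]{FranzenReineke}}]\label{thmFR}
The restriction map $\C[x]^W\to\cH_d$ is surjective, and its kernel is spanned by the products \eqref{shuffle} with $\theta(|g|)>0$. In particular $\cH_d$, and likewise each $\cH_e$, has no odd part.
\end{theorem}

If there are stable representations of dimension $e$, then $IH^\ast(X_e)$ is the lowest piece of the perverse filtration on $\cH_e$. In this case put $\mathfrak g_e:=\bigoplus_{k\geq0}u^k\cdot IH^\ast(X_e)\subseteq\cH_e$, where $u$ is the sum of all the variables. Otherwise put $\mathfrak g_e:=0$.

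\begin{theorem}[Davison-Meinhardt {\cite[Theorems A, C and D]{DavisonMeinhardt}}]\label{thmDM}
The perverse filtration is increasing, exhaustive, bounded below on each $\cH_e$ and compatible with $\ast$. The product on $\gr\cH$ satisfies $fg=(-1)^{\chi(|f|,|g|)}gf$, and $\gr\cH$ is freely generated by the spaces $\gr\mathfrak g_e$ subject to this rule.
\end{theorem}
In \cite{DavisonMeinhardt} the form $\chi$ is assumed symmetric on all dimension vectors of slope zero. One reduces to that case by replacing $\theta$ with a nearby real form whose kernel in $\Z^I$ is the saturation of $L$; this does not change stability in dimensions $e\leq d$.

\subsection{Twisted commutators}
For $|f|+|g|=d$ define
\[
[f,g]:=f\ast g-c^{|g|}\,g\ast f\in\cH_d,
\]
and let $\cI$ be the span of these elements. It is graded because $\chi$ is symmetric on $\cE$. It is also an ideal for the cup product: if $P\in\C[x]^W$ is written as $\sum_j P'_j(x_{S^c})P''_j(x_S)$, then $P\cdot[f,g]=\sum_j[P'_jf,P''_jg]$.

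\begin{pro}\label{cocentre}
We have $\cH_d=\cI\oplus\mathfrak g_d$.
\end{pro}
\begin{proof}
Since $c^d=1$, we have $[1,f]=[f,1]=0$. Expanding both sides shows that
\begin{align}\label{cyclic}
[f,g\ast g']=[f\ast g,g']+c^{|g'|}[g'\ast f,g].
\end{align}
Let $\cI_k$ be the span of the $[f,g]$ such that the perverse degrees of $f$ and $g$ add up to at most $k$. The bracket induces a bilinear symbol on $\gr\cH$ with values in $\bigoplus_k\cI_k/\cI_{k-1}$, which again satisfies \eqref{cyclic}. Consider the natural map
\[
\phi:\bigoplus_k\cI_k/\cI_{k-1}\to\gr\cH_d,\qquad [f,g]\mapsto\gamma(g)\,fg,
\]
where $\gamma(g):=1-(-1)^{\chi(|g|,d-|g|)}c^{|g|}$. Regularity says that $\gamma(g)\neq0$ when $|g|\in\cE$. Choose homogeneous bases of the $\gr\mathfrak g_e$ as generators. Then the image of $\phi$ is the span of the monomials of length at least two.

We claim that $\phi$ is injective. By \eqref{cyclic} and induction on the length of the second entry, its source is spanned by the symbols $[f,g]$ where $g$ is a generator and $f\neq1$ is a monomial. Let $g,g'$ be generators, let $f$ be a monomial, possibly equal to $1$, and put $\epsilon:=(-1)^{\chi(|g|,|g'|)}$. From \eqref{cyclic} and the commutation rule we get
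\begin{align*}
[f,gg']&=[fg,g']+\epsilon(1-\gamma(g'))\,[fg',g],\\
[f,g'g]&=[fg',g]+\epsilon(1-\gamma(g))\,[fg,g'].
\end{align*}
Since $gg'=\epsilon g'g$, it follows that
\[
\gamma(g)\,[fg,g']=\epsilon\,\gamma(g')\,[fg',g].
\]
A monomial vanishes exactly when it repeats a generator $g$ with $\chi(|g|,|g|)$ odd. Taking $g=g'$ shows that the symbols lying over such a monomial vanish. For a nonzero monomial, the same equality shows that all the symbols lying over it are proportional. The nonzero monomials are linearly independent, so the claim follows.

Thus the leading terms of the nonzero elements of $\cI$ span exactly the decomposable part of $\gr\cH_d$. This part is a complement to $\gr\mathfrak g_d$, and we conclude by induction on the filtration.
\end{proof}

Let $\pi:[V^{\mathrm{ss}}/G]\to X$ be the quotient map, and let $\tau\in\cH_d$ be the pullback of the class in $H^{2n}(X)$ of a stable point.

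\begin{pro}\label{classicalRing}
Consider the graded ring $R:=\cH_d/(\cI+u\cH_d)$. The map $IH^\ast(X)\to R$ is an isomorphism. If $\beta,\beta'\in IH^\ast(X)$ have complementary degrees, then $\beta\beta'=(\beta,\beta')\,\tau$ in $R$, where $(\beta,\beta')$ is the intersection pairing.
\end{pro}
\begin{proof}
By Proposition \ref{cocentre}, $\cH_d/\cI\simeq IH^\ast(X)\otimes\C[u]$ as $\C[u]$-modules, which gives the first claim.

The second is a version of \cite[Proposition 3.5]{Kiem}. Let $\mathcal K$ be the intersection complex, shifted so that it is the constant sheaf on the stable locus $X^{\mathrm{st}}$. The inclusion $IH^\ast(X)\subseteq\cH_d$ comes from a morphism $\mathcal K\to R\pi_\ast\C$ which is the unit over $X^{\mathrm{st}}$. Hence $\beta\beta'$ is the image of $\beta\otimes\beta'\in H^{2n}(X,\mathcal K\otimes\mathcal K)$. Along a stratum of codimension $k\geq1$ the stalks of $\mathcal K\otimes\mathcal K$ lie in degrees at most $2k-2$. Therefore $H^i(X\setminus X^{\mathrm{st}},\mathcal K\otimes\mathcal K)=0$ for $i>2n-2$, and
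\[
H^{2n}(X,\mathcal K\otimes\mathcal K)\simeq H^{2n}_c(X^{\mathrm{st}}).
\]
By definition of the intersection pairing, $\beta\otimes\beta'$ is $(\beta,\beta')$ times the class of a point, and the latter maps to $\tau$.
\end{proof}

\section{The Bethe algebra}
\subsection{Finite parts and residues}\label{subsectionResidues}
We recall two standard tools. Let $Z$ be an affine scheme of finite type over a complete noetherian local ring. If $z$ is an isolated point of the closed fibre, then $\Spec\cO_{Z,z}$ is finite over the base and is open and closed in $Z$ \cite[Tag 04GJ]{Stacks}. When the closed fibre is finite, we call the union of these pieces the \textit{finite part} of $Z$.

Next, let $U$ be smooth of relative dimension $l$ over a noetherian ring, let $\omega$ be a relative $l$-form and let $f_1,\dots,f_l$ be functions on $U$. If $Z$ is an open and closed subscheme of their zero locus which is finite over the base, the Grothendieck residue $\Res_Z\big(\omega/f_1\cdots f_l\big)$ is an element of the base ring \cite[Appendix A]{Conrad}. It depends only on the restriction of $\omega$ to $Z$, is additive in $Z$ and commutes with base change. At a simple zero it equals $\omega/(df_1\wedge\dots\wedge df_l)$. Finally, it obeys the \textit{transformation law}: it does not change if $f$ is replaced by another system $Mf$ of equations for $Z$ and $\omega$ by $\det(M)\,\omega$.

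\subsection{The scheme of Bethe roots}
Genericity of $\theta$ enters the Bethe equations through the following lemma. A \textit{level set} of $x\in\C^A$ is a nonempty fibre of the map $a\mapsto x_a$.

\begin{lem}\label{levelSets}
Suppose that $F_S(x)=0$ whenever $\theta(S)>0$. If $S$ is a level set of $x$ of dimension $e$, then $\theta(S)=0$ and $F_S(x)=(-1)^{r(e,d-e)}F_{S^c}(x)\neq0$.
\end{lem}
\begin{proof}
Every factor of $F_S(x)$ and $F_{S^c}(x)$ is a difference of two distinct numbers. Hence $\theta(S)\leq0$ and $\theta(S^c)\leq0$, so $\theta(S)=0$. Let $S'$ be another level set, of dimension $e'$, and let $y,y'$ be the values of $x$ on $S,S'$. The arrows between the two sets contribute $(y-y')^{r(e',e)}$ to $F_S$ and $(y'-y)^{r(e,e')}$ to $F_{S^c}$. The exponents agree because $e,e'\in\cE$.
\end{proof}

Consider the ring
\[
\fB^T:=\C[\ft][[t]]\big/\big(F_S-\sigma(q)^SF_{S^c}\;\vert\;\theta(S)\geq0\big).
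\]

\begin{lem}\label{finiteBethe}
The ring $\fB^T/(t)$ is supported at the origin of $\ft$, and $\fB^T$ is finite over $\C[[t]]$. The scheme $\Spec\fB^T[t^{-1}]$ is open and closed in the scheme of solutions of \eqref{bethe}, and its geometric points are the Bethe roots.
\end{lem}
\begin{proof}
Let $x$ be a zero of the relations at $t=0$ and let $S\neq A$ be a level set, of dimension $e$. Lemma \ref{levelSets} gives $e\in\cE$ and $\sigma(c)^e=(-1)^{r(e,d-e)}$, contradicting Lemma \ref{existenceB}. So $x=0$ in $\ft$. It follows that $\fB^T$ is the coordinate ring of the finite part of the $\C[[t]]$-scheme defined by the relations.

Since $\sigma(q)^A=1$, after inverting $t$ the relation holds for every $S$. Given an arrow $i\to j$, let $S$ consist of all indices over vertices that can be reached from $j$, including $j$. Then $F_{S^c}=1$, so $F_S$ is a unit. As the quiver is acyclic, the weights of the given arrow divide $F_S$. Hence all weights are invertible, and the relations are equivalent to \eqref{bethe}. A solution belongs to the finite part exactly when it specialises to the origin.
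\end{proof}

\begin{definition}
The \textit{Bethe algebra} $\fB$ is the quotient of $\C[\ft]^W[[t]]$ by the ideal of those $P$ such that $P\vdm=0$ in $\fB^T$. It carries the functional
\[
\langle P\rangle_\fB:=\frac1{|W|}\Res_{\Spec\fB^T[t^{-1}]}\frac{P\prod_{\alpha\in\Delta}\alpha\,\prod_{\rho\in\fA}\rho^{-1}\,d\mu}{\prod_{a\neq a_0}\big(p_a/\sigma(q)_a-1\big)}\in\C((t)).
\]
\end{definition}
Multiplication by $\vdm$ identifies $\fB$ with the $W$-anti-invariant part of $\fB^T$.

\begin{pro}\label{classicalLimit}
The natural map $\C[\ft]^W\to R$ induces an isomorphism of graded rings $\fB/(t)\simeq R$.
\end{pro}
\begin{proof}
Let $J\subseteq\C[x]$ be generated by the relations at $t=0$. These are $J_S:=F_S$ for $\theta(S)>0$ and $J_S:=F_S-\sigma(c)^SF_{S^c}$ for $\theta(S)=0$. The anti-invariant part of $J$ is spanned by the antisymmetrisations of the multiples of the $J_S$.

Antisymmetrising first over the stabiliser of $S$, we may restrict to multiples of the form $f(x_{S^c})g(x_S)J_S\,\vdm/E_S$ with $f$ and $g$ symmetric. Up to a nonzero constant, the antisymmetrisation of such an element is
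\[
\vdm\sum_{S'}f(x_{S'^c})\,g(x_{S'})\,\frac{J_{S'}}{E_{S'}},
\]
where $S'$ runs over the subsets with the same dimension $e$ as $S$. If $\theta(S)>0$ the sum is $f\ast g$. If $\theta(S)=0$ it is $f\ast g-c^eg\ast f$, by \eqref{signSigma} and the equality $E_{S^c}=(-1)^{\sum_ie_i(d_i-e_i)}E_S$. By Theorem \ref{thmFR}, division by $\vdm$ therefore identifies the anti-invariant part of $\C[x]/J$ with $\cH_d/\cI$. We conclude by setting $u=0$, since $\C[x]=\C[\ft][u]$, each $J_S$ lies in $\C[\ft]$, and taking anti-invariants is exact.
\end{proof}

\section{Quasimap invariants}
\subsection{The framed resolution}
Let $V':=V\oplus\bigoplus_i\mathrm{Hom}(\C^{\nu_i},\C^{d_i})$. Fix an integer $K>N$ and set $\theta':=K\theta+\nu$. For nonempty $S$ we have $\theta'(S)>0$ if $\theta(S)\geq0$ and $\theta'(S)<0$ otherwise. By King's criterion, a framed representation is $\theta'$-semistable exactly when it is $\theta$-semistable and every proper subrepresentation $M'$ containing the framing has $\theta(M')>0$. The groups $G$ and $T$ act freely on their semistable loci in $V'$, with projective quotients. The quotient $Y:=V'\git G$ is the framed moduli space \cite{EngelReineke}, of dimension $n+N-1$.

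The degree of a quasimap pairs nonnegatively with the whole chamber of $\theta'$, whose closure contains $\theta$. Hence, writing $t=s^Kt'$, the series $\langle P\rangle^Y_g$ belong to $\C[[s,t']]\subseteq\C((s))[[t]]$.

Put $x^S:=\prod_{a\in S}x_a^{\nu_a}$. Let $Z$ be the subscheme of the affine space with coordinates $x_a$ over $\C[s^{\pm1},t]$ defined by
\begin{equation}\label{framedRelations}
\begin{aligned}
x^SF_S&=s^{\nu(S)}\sigma(q)^SF_{S^c}&&\text{for }S\neq\emptyset,\ \theta(S)\geq0,\\
F_{S^c}&=s^{-\nu(S)}\sigma(q)^{-S}x^SF_S&&\text{for }\theta(S)<0.
\end{aligned}
\end{equation}
As in Lemma \ref{finiteBethe}, once $t$ is inverted all the $x_a$ and all the weights are units on $Z$, and $Z$ is cut out by the functions
\[
f_a:=(x_a/s)^{\nu_a}\,p_a/\sigma(q)_a-1.
\]

\begin{lem}\label{unitCircle}
In the coordinates $y_a:=x_a/s$, the fibre of $Z$ over $t=0$ is the product of $\Spec\C[s^{\pm1}]$ with a finite scheme. At each point of the latter, $|y_a|=1$ for all $a$.
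\end{lem}
\begin{proof}
At $t=0$ the relations are equivalent to $F_S(y)=0$ for $\theta(S)>0$ and $y^SF_S(y)=\sigma(c)^SF_{S^c}(y)$ for $\theta(S)=0$; here we use that $\kappa$ vanishes on $\cE$. If $S$ is the level set containing $a$, Lemma \ref{levelSets} gives $y_a^{\nu(S)}=\pm c^S$.
\end{proof}

For a field $k\supseteq\C(s)$, let $Z_k$ be the finite part of $Z$ over $k[[t]]$. Set $\Lambda:=\C[s^{\pm1}][[t]]$. The next result is proven in Appendix \ref{appendixResidue}. It does not follow from the Vafa-Intriligator formula of \cite{Ontani}, because $V'\git T$ need not be semi-positive.

\begin{pro}\label{framedResidue}
For $P\in\C[x]^W$ the series $\langle P\rangle_0^Y$ belongs to $\Lambda$. If $P$ is homogeneous, its constant term in $t$ is a scalar multiple of $s^{\deg P-\dim Y}$. For every field $k\supseteq\C(s)$ we have
\[
\langle P\rangle^Y_0=\frac1{|W|}\Res_{Z_k[t^{-1}]}\frac{P\prod_{\alpha\in\Delta}\alpha\,\prod_{\rho\in\fA}\rho^{-1}\,(x^A)^{-1}\bigwedge_adx_a}{\prod_af_a}.
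\]
\end{pro}

To pass to higher genus we use the degeneration formula for relative quasimaps (see \cite[Section 6.5]{Okounkov}, and \cite[Section 6.3]{CKM} and \cite{CaoZhao} for gluing in cohomology). It says that the invariants of the smooth target $Y$ form a topological field theory. Precisely, $H^\ast(Y)\otimes\C[[s,t']]$ is a commutative Frobenius algebra deforming $H^\ast(Y)$, it receives a ring homomorphism from $\C[x]^W$ deforming the Kirwan map, and $\langle P\rangle^Y_g$ is the trace of the image of $P$ times the $g$-th power of the handle element.

\begin{lem}\label{genusReduction}
Let $\cA$ be the quotient of $\Lambda[x]^W$ by the kernel of the pairing $\langle PP'\rangle_0^Y$. Then $\cA$ is free of finite rank over $\Lambda$, its pairing is perfect, and its handle element $\hdl_Y$ satisfies $\langle P\rangle^Y_g=\langle P\hdl_Y^g\rangle^Y_0$.
\end{lem}
\begin{proof}
The Kirwan map is surjective, so we can lift a basis of $H^\ast(Y)$ to homogeneous elements $b_i\in\C[x]^W$. By Nakayama's lemma they give a basis of the Frobenius algebra above. The matrix $\langle b_ib_j\rangle^Y_0$ thus has an inverse $(\mathsf{g}^{ij})$ over $\C[[s,t']]$, the handle element is $\sum\mathsf g^{ij}b_ib_j$, and $P-\sum\mathsf g^{ij}\langle Pb_i\rangle_0^Y\,b_j$ lies in the kernel of the pairing for all $P$.

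It remains to see that $\mathsf g^{ij}\in\Lambda$. By Poincar\'e duality $\sum_i(2\deg b_i-\dim Y)=0$, so by Proposition \ref{framedResidue} the determinant of the matrix is independent of $s$ modulo $t$. It is nonzero modulo $t$, hence a unit of $\Lambda$.
\end{proof}

\subsection{The dominant term}
Let $\Xi$ be the set of values taken by $h/s=\frac1N\sum_a\nu_ay_a$ on the finite scheme of Lemma \ref{unitCircle}, together with $1$. Each value is a weighted average of points of the unit circle. Therefore $\mathrm{Re}\,\xi<1$ for all $\xi\in\Xi\setminus\{1\}$, and the value $1$ can only be taken at $y=(1,\dots,1)$.

By the Nullstellensatz, $\prod_{\xi\in\Xi}(h/s-\xi)$ is nilpotent on $Z$ modulo any power of $t$. By Proposition \ref{framedResidue} the same holds in $\cA$. We obtain idempotents $\varepsilon_\xi$, both in $\cA$ and on $Z_k$, which add up to $1$. Modulo each power of $t$, the element $\varepsilon_\xi$ is a polynomial in $h/s$ and $(h-\xi s)\varepsilon_\xi$ is nilpotent. In particular $e^{h-\xi s}\varepsilon_\xi$ is a well defined element of $\cA$. Set
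\[
L_g(P):=(Ns^{N-1})^{1-g}\,\big\langle P\,\hdl_Y^g\,e^{h-s}\varepsilon_1\big\rangle_0^Y\in\Lambda.
\]

\begin{lem}\label{dominantTerm}
The coefficients of $\langle Pe^h\rangle^Y_g$ converge for all $s\in\C^\ast$, and
\[
\langle Pe^h\rangle^Y_g\big/\langle e^h\rangle_g^{\PP^{N-1}}-L_g(P)
\]
tends to zero coefficientwise as $s\to+\infty$.
\end{lem}
\begin{proof}
Modulo a power of $t$ and for a fixed $s\in\C^\ast$, the algebra $\cA$ is finite dimensional. So the exponential series converges there, and
\[
\langle Pe^h\rangle_g^Y=\sum_{\xi\in\Xi}e^{\xi s}\,\big\langle P\,\hdl_Y^g\,e^{h-\xi s}\varepsilon_\xi\big\rangle_0^Y.
\]
The coefficients of the brackets are Laurent polynomials in $s$. After division by $e^s$, the terms with $\xi\neq1$ decay exponentially, and so do the terms with $\zeta\neq1$ in \eqref{fibreSeries}.
\end{proof}

\subsection{The key proposition}
We have to show that no positive power of $s$ occurs in $L_g(P)$. Put $w:=1/s$ and $\eta:=h/s$, and use $\eta$ together with $\ft$ as coordinates. Then
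\[
y_a=\eta+w\bar x_a,\qquad\text{where}\quad\bar x_a:=x_a-h\in\C[\ft],\quad\sum_a\nu_a\bar x_a=0.
\]
The relations \eqref{framedRelations} become
\begin{equation}\label{relationsAtInfinity}
\begin{aligned}
y^SF_S&=\sigma(q)^SF_{S^c}&&\text{for }\theta(S)\geq0,\\
F_{S^c}&=\sigma(q)^{-S}y^SF_S&&\text{for }\theta(S)<0,
\end{aligned}
\end{equation}
where the $F_S$ are still evaluated at $x$. These equations define a scheme over $\C[[w,t]]$. At $w=0$ the relation for $S=A$ reads $\eta^N=1$, and for $\eta=1$ the others are the relations of $\fB^T$. By Lemma \ref{finiteBethe}, the point $(1,0)\in\C\times\ft$ is isolated in the closed fibre. Its local ring $\cO$ is therefore finite over $\C[[w,t]]$, and
\[
\cO/(w)=\fB^T.
\]

\begin{pro}\label{keyProposition}
The formula $\ell(P):=Ns^{N-1}\langle P\varepsilon_1\rangle_0^Y$ defines a $\C[[w,t]]$-linear map $\ell:\cO^W\to\C[[w,t]]$. The value $\ell(P)$ depends only on $P\vdm\in\cO$, and $\ell(P)\equiv\langle P\rangle_\fB$ modulo $w$. Moreover $e^{h-s}\varepsilon_1$ is represented by an element of $1+w\cO^W$.
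\end{pro}
\begin{proof}
Let $k:=\C((w))$. The spectrum of $\cO\otimes_{\C[[w,t]]}k[[t]]$ is open and closed in $Z_k$, so it is determined by its points over $t=0$. By Lemma \ref{unitCircle}, a point of $Z_k$ over $t=0$ has constant coordinates $y_a$ and $\eta$, and $\bar x_a=(y_a-\eta)/w$. It specialises to $(1,0)$ as $w\to0$ if and only if $y=(1,\dots,1)$. Hence $\cO\otimes k[[t]]$ is the factor cut out by $\varepsilon_1$.

We now apply Proposition \ref{framedResidue} to this factor. We have $\prod_a(1+f_a)=y^A$. By the transformation law we may replace $f_{a_0}$ with $y^A-1$, since the relevant determinant equals $1$ on $Z_k[t^{-1}]$. Also $x^A=s^N$ on $Z$, and $\bigwedge_adx_a=dh\wedge d\mu=s\,d\eta\wedge d\mu$ if $a_0$ is listed first. For $P\in\C[[w,t]][\eta,\ft]^W$ we obtain
\begin{align}\label{residueAtInfinity}
\ell(P)=\frac1{|W|}\Res_{\Spec\cO[t^{-1}]}\frac{N\,P\prod_{\alpha\in\Delta}\alpha\,\prod_{\rho\in\fA}\rho^{-1}\,d\eta\wedge d\mu}{(y^A-1)\prod_{a\neq a_0}\big(y_a^{\nu_a}p_a/\sigma(q)_a-1\big)}.
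\end{align}
Every element of $\cO^W$ is represented by such a $P$, and the right-hand side depends only on $P\vdm\in\cO$. It lies in $\C[[w,t]][t^{-1}]$, while the left-hand side lies in $\C((w))[[t]]$. So both lie in $\C[[w,t]]$.

Residues commute with base change, so we may set $w=0$ in \eqref{residueAtInfinity}. The first equation becomes $\eta^N-1$, and $N\,d\eta/(\eta^N-1)$ has residue $1$ at $\eta=1$. By the transformation law what remains is $\langle P\rangle_\fB$.

Finally, since $\sum_a\nu_a\bar x_a=0$, the relation $y^A=1$ gives $\eta^N-1\in w^2\cO$. The element $1+\eta+\dots+\eta^{N-1}$ is a unit of $\cO$, so $\eta-1=w^2b$, and by averaging we may take $b\in\cO^W$. Then $h-s=wb$ on our factor. The series $e^{wb}$ converges $w$-adically in $\cO$. Its image differs from the $t$-adic exponential $e^{h-s}\varepsilon_1$ by a multiple of every power of $h-s$, so the two agree.
\end{proof}

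\begin{lem}\label{normalisation}
The functional $\langle-\rangle_\fB$ takes values in $\C[[t]]$. Its reduction modulo $t$ is the functional on $R$ which vanishes in degrees below $2n$ and sends $\tau$ to $1$.
\end{lem}
\begin{proof}
The first claim follows from Proposition \ref{keyProposition}. If $P\in\C[\ft]^W$ is homogeneous, then modulo $t$ the series $\ell(P)$ is a multiple of $w^{n-\deg P}$, by Proposition \ref{framedResidue}. This gives the vanishing.

Let $P\in\C[\ft]^W$ be homogeneous of degree $n$ and represent $\tau$ in $\cH_d$. Such a $P$ exists by Theorem \ref{thmFR}, because $\tau$ is pulled back from $X$ and so lies in $H^\ast_{G/\C^\ast}(V^{\mathrm{ss}})$. By Lemma \ref{dominantTerm} and Proposition \ref{keyProposition}, it is enough to prove that $\langle Pe^h\rangle^Y_0\equiv\langle e^h\rangle_0^{\PP^{N-1}}$ modulo $t$.

Consider a quasimap from $\PP^1$ of degree $\delta$ with $\theta(\delta)=0$. Some $\theta$-semi-invariant on $V$ is nonzero at its generic point. This gives a nonzero section of a line bundle of degree zero, which vanishes nowhere. Hence the underlying representation is $\theta$-semistable at every point of $\PP^1$, and the induced map to $X$ is constant. We get a morphism $Q_0(Y,\delta)\to X$, and $\mathrm{CW}(P)$ is the pullback of the class of a stable point $[M]$.

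A quasimap over $[M]$ is a nonzero framing of $M\otimes\cO_{\PP^1}(j)$, up to scalars, for some $j\geq0$. Thus over $X^{\mathrm{st}}$ the moduli space is empty unless $\delta=jd$, and in that case it is an unobstructed $\PP^{N(j+1)-1}$-bundle with hyperplane class $\mathrm{CW}(h)$. Since $c^d=1$,
\[
\langle Pe^h\rangle_0^Y\equiv\sum_{j\geq0}\frac{s^{Nj}}{(Nj+N-1)!}=\langle e^h\rangle_0^{\PP^{N-1}}\pmod t.\qedhere
\]
\end{proof}

\subsection{The invariants of the singular quotient}
\begin{theorem}\label{thmExistence}
Let $P\in\C[\ft]^W$ and $g\geq0$. The coefficient of each power of $t$ in $\langle Pe^h\rangle^Y_g$ converges for all $s\in\C^\ast$. The coefficientwise limit $\langle P\rangle_g$ of $\langle Pe^h\rangle^Y_g/\langle e^h\rangle^{\PP^{N-1}}_g$ as $s\to+\infty$ exists and does not depend on $\nu$.
\end{theorem}

\begin{theorem}\label{thmQIH}
We have $QIH^\ast(X)=\fB$ and $\langle-\rangle_0=\langle-\rangle_\fB$. This ring is free of finite rank over $\C[[t]]$, with a perfect pairing. Its reduction modulo $t$ is $IH^\ast(X)$, as a graded vector space with pairing. If $\hdl$ is its handle element, then $\langle P\rangle_g=\langle P\hdl^g\rangle_0$ for all $g$.
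\end{theorem}

\begin{proof}[Proof of Theorems \ref{thmExistence} and \ref{thmQIH}]
Let $\beta_i\in\C[\ft]^W$ lift a basis of $R\simeq IH^\ast(X)$. By Proposition \ref{classicalLimit} and Nakayama's lemma they generate $\fB$. By Proposition \ref{classicalRing} and Lemma \ref{normalisation}, the matrix $\langle\beta_i\beta_j\rangle_\fB$ reduces modulo $t$ to the matrix of the intersection pairing, which is invertible. Hence the $\beta_i$ are a basis of $\fB$ and the pairing is perfect. Let $\hdl$ be the handle element of $\fB$.

By Proposition \ref{keyProposition} the matrix $\ell(\beta_i\beta_j)$ has an inverse $(\ell^{ij})$ over $\C[[w,t]]$, and the element $\hdl':=\sum\ell^{ij}\beta_i\beta_j$ reduces to $\hdl$ at $w=0$. By Nakayama's lemma the $\beta_i\vdm$ generate the anti-invariant part of $\cO$. It follows from \eqref{residueAtInfinity} that the $\beta_i\varepsilon_1$ span $\varepsilon_1\cA\otimes_\Lambda\C((w))[[t]]$, and so they are a basis of it. The trace of this factor is $\ell/(Ns^{N-1})$, so its handle element is
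\[
\hdl_Y\varepsilon_1=Ns^{N-1}\,\hdl'\varepsilon_1.
\]
Therefore $L_g(P)=\ell\big(P\,(\hdl')^g\,e^{h-s}\big)$. By Proposition \ref{keyProposition} this lies in $\C[[w,t]]$ and equals $\langle P\hdl^g\rangle_\fB$ at $w=0$. It also lies in $\Lambda$, so the coefficient of each power of $t$ is a polynomial in $w$. Lemma \ref{dominantTerm} now shows that the limit exists and that
\[
\langle P\rangle_g=\langle P\hdl^g\rangle_\fB.
\]
The right-hand side does not involve $\nu$. Since the pairing on $\fB$ is perfect, the case $g=0$ gives $QIH^\ast(X)=\fB$.
\end{proof}

\section{The Vafa-Intriligator formula}
\subsection{The formula}
\begin{theorem}[Vafa-Intriligator formula]\label{thmVI}
There are finitely many Bethe roots, and for $P\in\C[\ft]^W$
\[
\langle P\rangle_0=\frac1{|W|}\sum_{x}\Res_x\frac{P\prod_{\alpha\in\Delta}\alpha\,\prod_{\rho\in\fA}\rho^{-1}\,d\mu}{\prod_{a\neq a_0}\big(p_a/\sigma(q)_a-1\big)}.
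\]
If they are all simple, then for every $g\geq0$
\[
\langle P\rangle_g=\sum_{[x]}P(x)\left(\frac{D_\fA(x)\prod_{\rho\in\fA}\rho(x)}{\prod_{\alpha\in\Delta}\alpha(x)}\right)^{g-1},
\]
where the sum is over the free $W$-orbits of Bethe roots.
\end{theorem}
\begin{proof}
The first part is the equality $\langle P\rangle_0=\langle P\rangle_\fB$ together with Lemma \ref{finiteBethe}. Suppose the roots are simple and extend scalars to Puiseux series. Then $\fB^T$ becomes the algebra of functions on the set of roots. Since $\vdm$ vanishes exactly at the points with nontrivial stabiliser, $\fB$ becomes the algebra of functions on the set of free orbits. The Jacobian of the denominators at a root is $D_\fA$, so the functional gives the orbit of $x$ the weight $\prod\alpha(x)\big/\big(D_\fA(x)\prod\rho(x)\big)$. The handle element is the reciprocal of this weight, and we conclude by Theorem \ref{thmQIH}.
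\end{proof}

\begin{rem}\label{fanoCase}
If $\theta$ is a positive multiple of $\kappa$, the relations of $\fB^T$ are homogeneous for a grading in which $t$ has positive degree. Then every solution of \eqref{bethe} tends to $0$ with $t$ and $\langle P\rangle_g$ is a polynomial. One can set $t=1$ and sum over all complex solutions.
\end{rem}

\begin{rem}\label{smoothCase}
Suppose that $\cE$ is empty. Then $G/\C^\ast$ and $T/\C^\ast$ act freely on their semistable loci in $V$, and the argument of Appendix \ref{appendixResidue} applies to $V$ itself, with no variable $s$. It shows that the usual genus zero series of $X$ is $\langle P\rangle_\fB$. By the degeneration formula the two theories then agree in every genus. In the semi-positive case Theorem \ref{thmVI} gives the formula of \cite[Theorem 5.4]{Ontani}, whose series differs from ours by the factor $|W|$.
\end{rem}

\subsection{Donaldson-Thomas invariants}
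\begin{cor}\label{corCount}
We have $\langle1\rangle_1=\Omega_d(1)$. This number is the multiplicity of the sign representation of $W$ in the algebra of functions on the scheme of Bethe roots. If the roots are simple, it is the number of their free $W$-orbits.
\end{cor}
\begin{proof}
The trace of the handle element of a Frobenius algebra is its rank. By Theorem \ref{thmQIH}, all these numbers equal the rank of $\fB$.
\end{proof}

\begin{cor}\label{corDivisibility}
If $d$ is divisible by $m$, then $\Omega_d(y)$ is divisible by $1+y+\dots+y^{m-1}$.
\end{cor}
\begin{proof}
Let $\zeta$ be a root of unity whose order $l>1$ divides $m$. We must show that $\Omega_d(\zeta)=0$. The integer $\deg F_S-\deg F_{S^c}=\chi(e,d)-\chi(d,e)$ is divisible by $m$, so the substitution $x\mapsto\zeta x$ acts on $\fB^T$ and on $\fB$. As $\fB$ is free, the trace of $\zeta$ on $\fB[t^{-1}]$ equals its trace on $R$, which is $\Omega_d(\zeta)$. Since $\fB\vdm$ is the anti-invariant part of $\fB^T$, this is a linear combination of the traces of the operators $\zeta\gamma$ on $\fB^T[t^{-1}]$, for $\gamma\in W$. Such a trace vanishes if $\zeta\gamma$ fixes no Bethe root.

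Suppose that $x$ is a fixed root, normalised by $\sum_ax_a=0$. At each vertex $i$, the multiset of coordinates of $x$ is invariant under multiplication by $\zeta$. Its nonzero elements form orbits of size $l$. As $l$ divides $d_i$, it also divides the number of zeros. We can therefore write $A=S\times\Z/l$, compatibly with the vertices, so that $x_{(a,j)}=\zeta^jx_a$. The subset $S=S\times\{0\}$ has dimension $e=d/l\in\cE$.

An arrow from the vertex of $a\in S$ to the vertex of $b\in S$ contributes $\prod_{j\neq0}(x_b-\zeta^jx_a)$ to $F_S(x)$ and $\prod_{j\neq0}(\zeta^jx_b-x_a)$ to $F_{S^c}(x)$. The ratio of the two products is $\prod_{j\neq0}\zeta^j=(-1)^{l-1}$. The Bethe equations now give
\[
\sigma(c)^e=F_S(x)/F_{S^c}(x)=(-1)^{(l-1)r(e,e)}=(-1)^{r(e,d-e)},
\]
which contradicts Lemma \ref{existenceB}.
\end{proof}

\begin{ex}[Kronecker modules of dimension $(2,2)$]
Consider two vertices joined by $r\geq3$ arrows, with $d=(2,2)$ and $\theta=(-1,1)$. For $r=4$, the space $X$ is the singular double cover of $\PP^9$ branched along the locus of singular quadric surfaces. We have $\cE=\{(1,1)\}$, and $c=((-1)^{r+1},1)$ is regular.

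Let $x_1,x_2$ lie over the source and $x_3,x_4$ over the sink, and put $\rho_{ba}:=x_b-x_a$. The Bethe equations are
\[
(\rho_{31}\rho_{32})^r=(\rho_{41}\rho_{42})^r=-t,\qquad(\rho_{31}\rho_{41})^r=(\rho_{32}\rho_{42})^r=(-1)^rt.
\]
In terms of $\omega:=\rho_{32}/\rho_{41}$, $\omega':=\rho_{31}/\rho_{42}$ and $H:=x_3+x_4-x_1-x_2$ they become
\[
\omega^r=(\omega')^r=(-1)^{r+1},\qquad H^{2r}=-t\,(1+\omega)^r(1+\omega')^r.
\]
All roots are simple, because $D_\fA=2r^3H/(\rho_{31}\rho_{32}\rho_{41}\rho_{42})$ and $\omega,\omega'\neq-1$. An orbit is free exactly when $\omega'\neq\omega^{\pm1}$. Corollary \ref{corCount} gives
\[
\dim IH^\ast(X)=\begin{cases}r(r-1)^2/2&\text{for $r$ odd},\\ r^2(r-2)/2&\text{for $r$ even},\end{cases}
\]
that is $6,16,40$ for $r=3,4,5$. For $r=3$ the variety $X$ is $\PP^5$. The six free orbits are given by $H^6=8t$ and the handle element is $6H^5$, so we find the quantum cohomology of $\PP^5$ with parameter $8t$. With the opposite sign of $c_1$ the $B$-field is not regular, and $\omega=\omega'=-1$ gives a curve of solutions.
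\end{ex}

\appendix
\section{Proof of Proposition \ref{framedResidue}}\label{appendixResidue}
\subsection{Abelianisation and fixed loci}
Set $z_a:=s^{\nu_a}\sigma(q)_a$. The non-equivariant abelianisation formula \cite[Theorem 3.2]{Ontani} needs no positivity, and it states that
\[
\langle P\rangle_0^Y=\frac1{|W|}\,\Phi\Big(P\prod_{\alpha\in\Delta}\alpha\Big),\qquad
\Phi(f):=\sum_{\lambda\in\Z^A}z^\lambda\int_{[Q_0(V'\git T,\lambda)]^{\mathrm{vir}}}\mathrm{CW}(f).
\]
Let $\fA'$ be the list of weights of $V'$, obtained from $\fA$ by adding $\nu_a$ copies of each $x_a$. We let an auxiliary torus scale the coordinates of $V'$, with equivariant parameters $m_\rho$ for $\rho\in\fA'$, and we write $\Phi^m(f)\in\C[m][[s,t']]$ for the equivariant series.

The elements of $\fA'$ are the edges of a graph on $A\cup\{\infty\}$, and the bases $\Sigma\subseteq\fA'$ are its spanning trees. Each is a basis over $\Z$, and the vectors $\lambda_\rho$ of the dual basis have the form $\pm1_S$. The fixed points of $V'\git T$ correspond to the trees with $\theta'(\lambda_\rho)>0$ for all $\rho\in\Sigma$, and we consider only those. For them $\theta(\lambda_\rho)\geq0$, and $z^{\lambda_\rho}$ lies in the maximal ideal of $\C[[s,t']]$.

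By the description of toric quasimap spaces in \cite[Example 2.1]{Ontani}, the fixed locus in degree $\lambda$ attached to $\Sigma$ is $\prod_{\rho\in\Sigma}\PP^{\langle\lambda,\rho\rangle}$. Its hyperplane classes are $v_\rho:=\rho+m_\rho$, and its virtual normal bundle has Euler class $\prod_{\rho\notin\Sigma}(\rho+m_\rho)^{1+\langle\lambda,\rho\rangle}$.

In particular, a degree $\lambda$ which contributes is a nonnegative integral combination of the $\lambda_\rho$ for some $\Sigma$. If $\theta(\lambda_\rho)=0$ then $\kappa(\lambda_\rho)=0$. Hence $\kappa(\lambda)$ is bounded in terms of $\theta(\lambda)$, and it vanishes when $\theta(\lambda)=0$. On the other hand, a homogeneous $P$ contributes non-equivariantly only if $\deg P=\dim Y+\kappa(\lambda)+\nu(\lambda)$. This proves the first two claims of the proposition.

\subsection{The computation}
Let $\mathbb F$ be the fraction field of $\C[[m]]$. Fix $\Sigma$, use the $v_\rho$ for $\rho\in\Sigma$ as coordinates, and consider the units $\varphi_\rho:=\prod_{\rho'\notin\Sigma}(\rho'+m_{\rho'})^{\langle\lambda_\rho,\rho'\rangle}$ of $\mathbb F[[v]]$. By localisation, the contribution of $\Sigma$ to $\Phi^m(f)$ is
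\[
\sum_{j\in\Z_{\geq0}^\Sigma}\ \prod_{\rho\in\Sigma}z^{j_\rho\lambda_\rho}\cdot[v^j]\left(f\prod_{\rho\notin\Sigma}(\rho+m_\rho)^{-1}\prod_{\rho\in\Sigma}\varphi_\rho^{-j_\rho}\right),
\]
where $[v^j]$ extracts a coefficient. The equations $v_\rho\varphi_\rho=z^{\lambda_\rho}$ have a unique solution $x_\Sigma$ over $\mathbb F[[s,t']]$ with all $v_\rho$ in the maximal ideal. By the Lagrange-Good inversion formula \cite{Good}, the sum above is the value at $x_\Sigma$ of
\begin{align}\label{goodTerm}
\frac{f}{\prod_{\rho\in\fA'}(\rho+m_\rho)\cdot\det\big(\partial\log(v_\rho\varphi_\rho)/\partial v_{\rho'}\big)_{\rho,\rho'\in\Sigma}}.
\end{align}
Replace every $\rho\in\fA'$ by $\rho+m_\rho$ in the functions $f_a$, and call the results $f_a^m$. As $\Sigma$ is a basis over $\Z$, the equations $v_\rho\varphi_\rho=z^{\lambda_\rho}$ are equivalent to $f^m_a=0$, and the determinant in \eqref{goodTerm} is the Jacobian of the $f_a^m$ at $x_\Sigma$. So \eqref{goodTerm} is the residue at $x_\Sigma$ of
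\[
\Theta:=\frac{f\prod_{\rho\in\fA'}(\rho+m_\rho)^{-1}\bigwedge_adx_a}{\prod_af_a^m}.
\]

It remains to remove the equivariant parameters. The same replacement in \eqref{framedRelations} defines a scheme over $\C[[m,s,t']]$. Modulo $(s,t')$ its equations are
\[
\prod_{\rho\in\fA',\ \langle\lambda,\rho\rangle>0}(\rho+m_\rho)=0\qquad\text{for }\lambda=\pm1_S\text{ with }\theta'(\lambda)>0.
\]
By King's criterion these generate the Stanley-Reisner ideal, so they present the equivariant cohomology of $V'\git T$. This ring is finite over $\C[m]$, and over $\mathbb F$ it is a product of copies of $\mathbb F$ indexed by the trees $\Sigma$.

Let $Z^m$ be the finite part of our scheme. By Nakayama's lemma, its base change to $\mathbb F[[s,t']]$ is a disjoint union of closed subschemes of $\Spec\mathbb F[[s,t']]$, one for each $\Sigma$. It is therefore the union of the sections $x_\Sigma$. We conclude that
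\[
\Phi^m(f)=\Res_{Z^m[(st')^{-1}]}\Theta.
\]
Both sides belong to $\C[[m,s,t']][(st')^{-1}]$, so we can set $m=0$.

Finally, change the base along $\C[[s,t']]\to\C((s))[[t]]$. At $m=t'=0$ the relations are homogeneous in $(x,s)$ and define a finite scheme modulo $s$, so they define a scheme which is finite over $\C[s]$. Hence the base change of $Z^m$ contains the whole fibre of $Z$ over $t=0$, and it equals $Z_k$ for $k=\C((s))$. This proves the residue formula for this field. Finite parts and residues are compatible with extensions of $k$, so the formula holds for $k=\C(s)$, and then for every field containing it. \qed

\begin{thebibliography}{OSX25}
\bibitem[Ber94]{Bertram} A. Bertram, \textit{Towards a Schubert calculus for maps from a Riemann surface to a Grassmannian}, Internat. J. Math. 5 (1994).
\bibitem[BP09]{BradenProudfoot} T. Braden and N. Proudfoot, \textit{The hypertoric intersection cohomology ring}, Invent. Math. 177 (2009).
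\bibitem[CKM14]{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \textit{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem[Con00]{Conrad} B. Conrad, \textit{Grothendieck duality and base change}, Lecture Notes in Math. 1750, Springer, 2000.
\bibitem[CZ23]{CaoZhao} Y. Cao and G. Zhao, \textit{Quasimaps to quivers with potentials}, arXiv:2306.01302.
\bibitem[DM20]{DavisonMeinhardt} B. Davison and S. Meinhardt, \textit{Cohomological Donaldson-Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. 221 (2020).
\bibitem[ER09]{EngelReineke} J. Engel and M. Reineke, \textit{Smooth models of quiver moduli}, Math. Z. 262 (2009).
\bibitem[FR18]{FranzenReineke} H. Franzen and M. Reineke, \textit{Semistable Chow-Hall algebras of quivers and quantized Donaldson-Thomas invariants}, Algebra Number Theory 12 (2018).
\bibitem[GGI16]{GGI} S. Galkin, V. Golyshev and H. Iritani, \textit{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
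\bibitem[Goo60]{Good} I. J. Good, \textit{Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes}, Proc. Cambridge Philos. Soc. 56 (1960).
\bibitem[HF23]{HLH} D. Halpern-Leistner and A. Fernandez Herrero, \textit{The structure of the moduli of gauged maps from a smooth curve}, arXiv:2305.09632.
\bibitem[Hor13]{Hori} K. Hori, \textit{Duality in two-dimensional $(2,2)$ supersymmetric non-abelian gauge theories}, J. High Energy Phys. (2013).
\bibitem[HT07]{HoriTong} K. Hori and D. Tong, \textit{Aspects of non-abelian gauge dynamics in two-dimensional $\mathcal N=(2,2)$ theories}, J. High Energy Phys. (2007).
\bibitem[IK23]{IritaniKoto} H. Iritani and Y. Koto, \textit{Quantum cohomology of projective bundles}, arXiv:2307.03696.
\bibitem[JS12]{JoyceSong} D. Joyce and Y. Song, \textit{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
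\bibitem[Kie04]{Kiem} Y.-H. Kiem, \textit{Intersection cohomology of quotients of nonsingular varieties}, Invent. Math. 155 (2004).
\bibitem[Kin94]{King} A. King, \textit{Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994).
\bibitem[KS11]{KS} M. Kontsevich and Y. Soibelman, \textit{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson-Thomas invariants}, Commun. Number Theory Phys. 5 (2011).
\bibitem[LT00]{LermanTolman} E. Lerman and S. Tolman, \textit{Intersection cohomology of $S^1$ symplectic quotients and small resolutions}, Duke Math. J. 103 (2000).
\bibitem[MO07]{MarianOprea} A. Marian and D. Oprea, \textit{Virtual intersections on the Quot scheme and Vafa-Intriligator formulas}, Duke Math. J. 136 (2007).
\bibitem[MP15]{McBreenProudfoot} M. McBreen and N. Proudfoot, \textit{Intersection cohomology and quantum cohomology of conical symplectic resolutions}, Algebr. Geom. 2 (2015).
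\bibitem[MR19]{MeinhardtReineke} S. Meinhardt and M. Reineke, \textit{Donaldson-Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. 754 (2019).
\bibitem[Oko17]{Okounkov} A. Okounkov, \textit{Lectures on K-theoretic computations in enumerative geometry}, IAS/Park City Math. Ser. 24 (2017).
\bibitem[Ont25]{Ontani} R. Ontani, \textit{A Vafa-Intriligator formula for semi-positive quotients of linear spaces}, arXiv:2505.17845.
\bibitem[OSX25]{OSX} R. Ontani, S. Sinha and W. Xu, \textit{Intersection theory of Hyperquot schemes on curves}, arXiv:2512.00578.
\bibitem[ST97]{SiebertTian} B. Siebert and G. Tian, \textit{On quantum cohomology rings of Fano manifolds and a formula of Vafa and Intriligator}, Asian J. Math. 1 (1997).
\bibitem[ST23]{SzenesTrapeznikova} A. Szenes and O. Trapeznikova, \textit{Intersection cohomology of type-A toric varieties}, arXiv:2305.08780.
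\bibitem[Sta]{Stacks} The Stacks Project Authors, \textit{The Stacks Project}.
\bibitem[SV04]{SzenesVergne} A. Szenes and M. Vergne, \textit{Toric reduction and a conjecture of Batyrev and Materov}, Invent. Math. 158 (2004).
\end{thebibliography}

\end{document}
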